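\documentclass[12pt]{amsart}
\usepackage{a4wide,amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{eg}[thm]{Example}
\theoremstyle{remark}
\newtheorem*{rmk}{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\Sd}{\mathbb{S}^d}
\newcommand{\Rd}{\mathbb{R}^d}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\supp}{supp}

\title[Optimal point separation on the hypersphere]{Optimal point separation on the hypersphere for all Riesz parameters $s>-2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that, for every $d\ge2$ and $s>-2$, the $n$-point configurations of minimal Riesz $s$-energy on $\Sd$ have separation distance and covering radius of the optimal order $n^{-1/d}$. This settles the separation problem for $0<s<d-2$, for logarithmic energy with $d\ge3$, for $-2<s<0$, and in the critical case $s=d$. The range $s>-2$ cannot be enlarged. For $s<d$ and a continuous external field, the same estimates hold locally wherever the extremal measure has a density bounded above and away from zero. An example shows that for $s<d-2$ smoothness of the field alone does not suffice. The main tool is a decay theorem for an approximate obstacle problem of arbitrary order. It also gives spherical cap discrepancy $O(n^{-1/d})$ for $-2<s<d-1$.
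\end{abstract}

\maketitle

\section{Introduction}

Throughout, $d\ge2$, and $\sigma_d$ is the normalized surface measure on the unit sphere $\Sd\subset\mathbb{R}^{d+1}$. We write $D(x,r)$ for the spherical cap with center $x$ and Euclidean radius $r$. The \emph{Riesz kernel} is $k_s(x,y):=k_s(|x-y|)$, where
\[
k_s(t):=t^{-s}\quad(s>0),\qquad k_0(t):=\log(1/t),\qquad k_s(t):=-t^{-s}\quad(s<0),
\]
and the \emph{potential} of a measure $\mu$ is $U_s^\mu(x):=\int k_s(x,y)\,d\mu(y)$. By an \emph{external field} we mean a lower semi-continuous function $Q:\Sd\to(-\infty,\infty]$ that is finite on a set of positive measure.

\begin{defn}
For $-2<s<d$, the \emph{$s$-extremal measure} $\mu_{Q,s}$ is the probability measure on $\Sd$ that minimizes $\int(U_s^\mu+2Q)\,d\mu$.
\end{defn}

\begin{defn}
An \emph{$n$-point $(Q,s)$-Fekete set} is an $n$-tuple $X_n=(x_1,\dots,x_n)$ of points of $\Sd$ that minimizes
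\[
\sum_{i\ne j}\big[k_s(x_i,x_j)+Q(x_i)+Q(x_j)\big].
\]
For $Q\equiv0$ we speak of a \emph{minimal $s$-energy configuration}. When $s<0$, repeated points are not excluded in advance.
\end{defn}

Put $\delta(X_n):=\min_{i\ne j}|x_i-x_j|$. A sequence of configurations is \emph{well-separated} if $\delta(X_n)\ge cn^{-1/d}$ for some $c>0$. Brauchart, Dragnev and Saff \cite[Theorem~14]{BDS} proved well-separation of $(Q,s)$-Fekete sets for $d-2\le s<d$ and a class of fields given by potentials. They also recorded the expectation that minimal $s$-energy configurations are well-separated for $0\le s<d-2$. We prove this, as part of a result covering all $s>-2$.

The paper is arranged as follows. Section~\ref{sec:basic} collects the facts we need about extremal measures and states a decay theorem in $\Rd$ (Theorem~\ref{thm:decay}). Section~\ref{sec:sep} reviews earlier work and presents the results on separation and covering (Theorems~\ref{thm:main}, \ref{thm:field} and~\ref{thm:critical}) and on discrepancy (Theorem~\ref{thm:disc}). Section~\ref{sec:ex} gives fields to which the results apply, and a smooth field for which well-separation fails. All proofs are in Section~\ref{sec:proofs}.

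\section{Basic properties and a decay theorem}\label{sec:basic}

We use the following standard facts. For $0\le s<d$ see \cite[Propositions~3 and~11]{BDS}. For $-2<s<0$ the same proofs apply, since $k_s$ is then continuous and conditionally strictly positive definite \cite[Chapter~4]{BHS}.

\begin{prop}\label{prop:basic}
Let $-2<s<d$ and let $Q$ be an external field.
\begin{itemize}
\item[(i)] The measure $\mu_{Q,s}$ exists and is unique, and $U_s^{\mu_{Q,s}}+Q$ is constant $\mu_{Q,s}$-almost everywhere.
\item[(ii)] If $\mu$ is a probability measure of finite energy and $U_s^\mu+Q$ attains its minimum over $\Sd$ at every point of $\supp\mu$, then $\mu=\mu_{Q,s}$.
\item[(iii)] The normalized counting measures of any sequence of $(Q,s)$-Fekete sets converge weak-star to $\mu_{Q,s}$.
\end{itemize}
\end{prop}

For $-2<s<d$ we set
\[
\alpha:=\frac{d-s}{2},\qquad L:=(-\Delta)^\alpha\ \text{ on }\Rd,
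\]
and fix $\beta$ with
\begin{equation}\label{eq:beta}
\max\{0,-s/2\}<\beta<\min\{1,\alpha\}.
\end{equation}
Thus $0<s+2\beta<d$. Balls in $\Rd$ are denoted by $B(z,r)$, and $B_r:=B(0,r)$. The size of a function $w$ at location $z$ and scale $R$ is measured by
\[
T(w;z,R):=\int_{\Rd}\frac{|w(y)|\,dy}{(R+|y-z|)^{d+2\alpha}},\qquad \|w\|_*:=T(w;0,1).
\]
If $\|w\|_*<\infty$, then $Lw$ is defined as a distribution.

In the next theorem, $w_i(y)$ should be thought of as the cost of moving the $i$th point of a Fekete set to $y$, and $h$ as $n^{-1/d}$.

\begin{thm}[Decay theorem]\label{thm:decay}
Let $-2<s<d$, $\Lambda\ge1$ and $\gamma:=\min\{1,2\beta,2\alpha-2\beta\}$. There are $\eps_0,C>0$, depending only on $d,s,\beta,\Lambda$, with the following property. Let $0<h<\eps\le\eps_0$, and let $y_j$ be finitely many points of $B_3$ with masses $m_j>0$. Suppose that to each $y_i\in B_2$ there corresponds a function $w_i\ge0$ with $\|w_i\|_{L^1(\Rd)}\le\eps$ such that
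\begin{itemize}
\item[(a)] $Lw_i=\sum_{j\ne i}m_j\delta_{y_j}-\rho_i$ in $B_3$, where $\Lambda^{-1}\le\rho_i\le\Lambda$;
\item[(b)] $w_i(y)=O(|y-y_i|^{2\beta'})$ as $y\to y_i$, for some $\beta'>\beta$;
\item[(c)] whenever $y_i,y_j\in B_2$, $0<r\le R\le1$ and $|y_i-y_j|\le R$,
\[
\int_{B(y_j,r)}w_i\le\Lambda\Big(\int_{B(y_j,r)}w_j+\int_{B(y_i,r)}w_i+h^dr^{2\alpha}(R/r)^{2\beta}\Big).
\]
\end{itemize}
Then
\[
T(w_i;y_i,R)\le C\eps^\gamma\qquad\text{for all }y_i\in B_1\text{ and }h/\eps\le R\le1.
\]
\end{thm}

Condition (b) is qualitative: its implied constant plays no role. Conditions (b) and (c) force $w_i$ to be small near all the points $y_j$, so that $w_i$ nearly solves an obstacle problem for $L$. When $s<d-2$ the order of $L$ exceeds two, and the maximum principle on which \cite{BDS} relies is lost. We use a localized energy inequality in its place.

\begin{rmk}
Energy methods for higher-order free boundary problems go back at least to Bernis \cite{Be}, and our induction on scales is of Campanato type. Differentiating the potential at a minimizing point, as in Lemma~\ref{lem:min} below, follows the spirit of Damelin and Maymeskul \cite{DM} and of Lieb's maximum principle argument (see \cite{Le,PS}). The passage to $\Rd$ by stereographic projection is as in \cite{DS,BDS}.
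\end{rmk}

\section{Application to point separation}\label{sec:sep}

Dahlberg \cite{Da} proved well-separation of minimal $s$-energy configurations for $s=d-1$. The logarithmic case on $\mathbb{S}^2$ is due to Rakhmanov, Saff and Zhou \cite{RSZ}, the range $d-1<s<d$ to Kuijlaars, Saff and Sun \cite{KSS}, and the range $d-2<s<d$ to Dragnev and Saff \cite{DS}. The paper \cite{BDS} treats $d-2\le s<d$ with external fields and explicit constants. Within this range there are also results on manifolds and in Euclidean space \cite{HRSV,PS}. For $s>d$, well-separation was proved by Kuijlaars and Saff \cite{KS}. Covering radius of order $n^{-1/d}$ is known for $s=d-1$ \cite{Da} and for $s>d$ \cite{HSW}. For microscopic equidistribution of Euclidean gases with $s\ge d-2$ see \cite{RS,PR,PeS}.

For $0<s<d-2$ the best separation bound known to us is $n^{-1/(s+2)}$ \cite{DM}. The problem for $0\le s<d-2$ is listed as open in \cite{MM} and, in 2026, in \cite{BKMS}. For $s=d$ the best bound known to us is $(n\log n)^{-1/d}$ \cite{HS}. Our main result closes these gaps.

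\begin{thm}\label{thm:main}
Let $d\ge2$ and $s>-2$. There are constants $c,C>0$, depending only on $d$ and $s$, such that every minimal $s$-energy configuration $X_n$ on $\Sd$ with $n\ge2$ satisfies
\begin{equation}\label{eq:main}
\delta(X_n)\ge cn^{-1/d}\qquad\text{and}\qquad\max_{x\in\Sd}\dist(x,X_n)\le Cn^{-1/d}.
\end{equation}
\end{thm}

\begin{rmk}
Both orders are optimal, by comparison of areas. So is the range of $s$. For $s\le-2$ and even $n$ we have $\sum|x_i-x_j|^{-s}\le2^{-s-2}\sum|x_i-x_j|^2\le2^{-s-1}n^2$, with equality when the points are divided equally between two antipodes.
\end{rmk}

For $s\le d$, Theorem~\ref{thm:main} is a special case of the next two results.

\begin{thm}\label{thm:field}
Let $-2<s<d$, let $Q$ be an external field, and let $\Omega\subset\Sd$ be open. Assume that $Q$ is finite and continuous on $\Omega$ and that, for some $a,b>0$,
\begin{equation}\label{eq:hyp}
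a\,\sigma_d\le\mu_{Q,s}\le b\,\sigma_d\qquad\text{on }\Omega.
\end{equation}
For every compact $K\subset\Omega$ there are $c,C,n_0>0$ such that all $(Q,s)$-Fekete sets with $n\ge n_0$ satisfy
\[
|x_i-x_j|\ge cn^{-1/d}\quad(x_i\in K,\ j\ne i),\qquad \dist(x,X_n)\le Cn^{-1/d}\quad(x\in K).
\]
\end{thm}

\begin{thm}\label{thm:critical}
Let $s=d$ and let $Q$ be a bounded external field. Then \eqref{eq:main} holds for all $(Q,d)$-Fekete sets with $n$ large, with constants depending only on $d$ and $\sup|Q|$.
\end{thm}

\begin{rmk}
Our constants are not explicit, and Theorem~\ref{thm:field} says nothing at the edge of $\supp\mu_{Q,s}$. For $d-2\le s<d$, the theorem of \cite{BDS} has explicit constants and holds up to the edge for the fields considered there. Proposition~\ref{prop:counter} shows that this feature does not survive for $s<d-2$.
\end{rmk}

The method also counts points in caps.

\begin{thm}\label{thm:disc}
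Assume the hypotheses of Theorem~\ref{thm:field} with $\Omega=\Sd$. For $n$ large, every $(Q,s)$-Fekete set and every cap $D$ of radius $Mn^{-1/d}$, $M\ge1$, satisfy
\[
\big|\#(X_n\cap D)-n\mu_{Q,s}(D)\big|\le C\begin{cases}M^{d-1},&-2<s<d-1,\\ M^{d-1}\log(2M),&s=d-1,\\ M^{s},&d-1<s<d.\end{cases}
\]
\end{thm}

In particular, the spherical cap discrepancy of minimal $s$-energy configurations is $O(n^{-1/d})$ for $-2<s<d-1$ and $O(n^{-(d-s)/d})$ for $d-1<s<d$. This improves the bounds of Brauchart, Wolff, and Marzo and Mas; see \cite{MM}. For logarithmic energy on $\mathbb{S}^2$, for instance, $n^{-1/3}$ becomes $n^{-1/2}$. For $s=d-1$ we obtain the bound $O(n^{-1/d}\log n)$ of G\"otz \cite{Go}; we do not remove the logarithm, as Korevaar's conjecture would require.

\section{Examples of external fields}\label{sec:ex}

\begin{eg}
Let $\rho$ be a probability density on $\Sd$ that is bounded above and away from zero, and put $Q=-U_s^{\rho\sigma_d}$. Then $Q$ is continuous and $\mu_{Q,s}=\rho\sigma_d$ by Proposition~\ref{prop:basic}(ii). Hence Theorems~\ref{thm:field} and~\ref{thm:disc} apply on the whole sphere. Up to an additive constant, this includes the field of a point charge outside the sphere whenever $0<s<d$ and the signed equilibrium density in \cite[Proposition~18]{BDS} is strictly positive.
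\end{eg}

Extremal measures for $s<d-2$ can be singular even when the field is smooth; see for instance \cite{CSW}. This phenomenon gives the following example.

\begin{prop}\label{prop:counter}
Let $-2<s<d-2$. There is $Q\in C^\infty(\Sd)$ such that $n^{1/d}\delta(X_n)\to0$ for every sequence of $(Q,s)$-Fekete sets. If $s>0$, then $Q$ can be taken to be the $s$-potential of a positive measure on $\Sd$.
\end{prop}

Potentials of positive measures satisfy the hypotheses on the field in \cite[Theorem~14]{BDS}. So that theorem is false for $0<s<d-2$ without a further assumption such as \eqref{eq:hyp}.

\section{Proofs}\label{sec:proofs}

The letters $c,C$ denote positive constants that may change from line to line.

\subsection{Proofs of Section~\ref{sec:basic}}

We recall some classical facts on the fractional Laplacian; compare \cite[Chapter~I]{La}. For $\lambda>0$ and $\varphi\in C_c^\infty(\Rd)$, the function $(-\Delta)^\lambda\varphi$ is smooth, is $O((1+|y|)^{-d-2\lambda})$, and has integral zero. Outside $\supp\varphi$ it equals $c_\lambda\int\varphi(y')|y-y'|^{-d-2\lambda}dy'$, where $c_\lambda<0$ if $0<\lambda<1$. This gives the first two of the following statements.
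\begin{itemize}
\item[(F1)] If $\varphi$ is supported in $B(z,R)$ and its derivatives of order $m$ are bounded by $C_mR^{-m}$, then $|\int wL\varphi|\le CR^d\,T(w;z,R)$.
\item[(F2)] If $w$ vanishes on a fixed neighborhood of a fixed compact set, then $|Lw|\le C\|w\|_*$ on that set.
\item[(F3)] For $-2<s<d$ there is $c_0>0$ such that $\int k_s(y,y')L\varphi(y)\,dy=c_0\varphi(y')$.
\end{itemize}
The rescaling $\tilde w(y)=R^{-2\alpha}w(z+Ry)$ satisfies $\|\tilde w\|_*=T(w;z,R)$. It preserves the bounds on $\rho_i$ in (a), and replaces $m_j$ by $m_j/R^d$ and, in (c), $h$ by $h/R$.

Fix a radial $\psi\in C_c^\infty(B_{1/2})$ with $\psi\ge0$ and $\int\psi=1$, and put $\psi_r(y):=r^{-d}\psi(y/r)$.

\begin{lem}\label{lem:min}
Let $w\ge0$, $\|w\|_*\le1$, and $w(y)=O(|y|^{2\beta'})$ as $y\to0$ for some $\beta'>\beta$. Suppose that $Lw=\mu-\rho$ in $B_1$, where $\mu$ is a positive measure and $|\rho|\le\Lambda$. Then
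\[
\int_{B_1}\frac{w(y)\,dy}{|y|^{d+2\beta}}+\int_{B_{1/4}}\frac{d\mu(y)}{|y|^{s+2\beta}}\le C(d,s,\beta,\Lambda).
\]
\end{lem}

\begin{proof}
Let $f:=w\mathbf{1}_{B_1}$. Then $\|f\|_{L^1}\le C$, and by (F2) we have $Lf=\mu-\tilde\rho$ in $B_{3/4}$ with $|\tilde\rho|\le C$. Since $0<s+2\beta<d$, a positive multiple $I$ of $|y|^{-s-2\beta}$ has Fourier transform $|\xi|^{2\beta-2\alpha}$. Take $\chi\in C_c^\infty(B_{1/2})$ with $0\le\chi\le1$ and $\chi=1$ on $B_{1/4}$, and define $H$ by
\[
\widehat H=|\xi|^{2\alpha}\,\widehat{(1-\chi)I}=|\xi|^{2\beta}-|\xi|^{2\alpha}\,\widehat{\chi I}.
\]
The second expression is continuous. The first decays rapidly at infinity, because all derivatives of $(1-\chi)I$ of high order are integrable. Hence $H$ is bounded, and
\[
(-\Delta)^\beta\psi_r=L\big((\chi I)*\psi_r\big)+H*\psi_r.
\]
Integration against $f$ gives, for $r<1/4$,
\[
\int(\chi I)*\psi_r\,d\mu-\int f\,(-\Delta)^\beta\psi_r\le C.
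\]
We have $|(-\Delta)^\beta\psi_r(y)|\le C|y|^{-d-2\beta}$, and $(-\Delta)^\beta\psi_r(y)\to c_\beta|y|^{-d-2\beta}$ as $r\to0$, with $c_\beta<0$. By the assumption at the origin, $f|y|^{-d-2\beta}$ is integrable. The lemma follows from Fatou's lemma in the first integral and dominated convergence in the second.
\end{proof}

In the setting of Theorem~\ref{thm:decay}, write
\[
T_i(R):=T(w_i;y_i,R),\qquad\theta_i(R):=R^{-d-2\alpha}\int_{B(y_i,R)}w_i.
\]
The central step is a superlinear improvement from one scale to the next.

\begin{lem}\label{lem:step}
There are $\eps_1,C>0$, depending only on $d,s,\beta,\Lambda$, such that the following holds under {\rm(a)--(c)}. If $8h\le R\le1$, $B(y_i,R/2)\subset B_2$, and $T_j(R)\le\eps_1$ for all $y_j\in B(y_i,R/2)$, then
\[
\theta_i(R/4)\le C\theta_i(R)^{3/2}+C(h/R)^\gamma.
\]
\end{lem}

\begin{proof}
After rescaling we may assume $y_i=0$ and $R=1$. Write $w=w_i$ and $\theta=\int_{B_1}w\le C\eps_1$, and write (a) as $Lw=\mu-\rho$ in $B_1$. We may assume $\theta>0$. Put
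\[
r:=\max\{h,\theta^{2/\gamma}\},\qquad v:=\psi_r*w\ge0.
\]
For small $\eps_1$ we have $\theta\le1$ and $r\le1/8$. Also $\|v\|_*\le C\eps_1$.

\emph{Step 1: an approximate complementarity condition.} For $y_j\in B_{1/2}$, Lemma~\ref{lem:min} applied to $w_j$ gives $\int_{B(y_j,r)}w_j\le Cr^{d+2\beta}$. This includes $j=i$. By (c) and $h\le r$,
\[
(\psi_r*v)(y_j)\le Cr^{-d}\int_{B(y_j,r)}w\le C\big(r^{2\beta}+r^{2\alpha-2\beta}\big)\le Cr^\gamma.
\]
Testing the equation with a fixed bump function and using (F1) gives $\mu(B_{1/2})\le C$. Therefore
\[
\int_{B_{3/8}}v\,(\psi_r*\mu)\le\int_{B_{1/2}}\psi_r*v\,d\mu\le Cr^\gamma.
\]
On $B_{3/8}$ we have $Lv=\psi_r*\mu-\psi_r*\rho\le\psi_r*\mu-\Lambda^{-1}$. So for every $\eta\in C_c^\infty(B_{3/8})$ with $0\le\eta\le1$,
\begin{equation}\label{eq:compl}
\int\eta^2v\,Lv+\frac1\Lambda\int\eta^2v\le Cr^\gamma.
\end{equation}

\emph{Step 2: a commutator estimate.} Let $\kappa:=\min\{\alpha,1/2\}$ and $\langle\xi\rangle:=(1+|\xi|^2)^{1/2}$. Then
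\[
\big||\xi|^{2\alpha}-|\xi'|^{2\alpha}\big|\le C|\xi-\xi'|^{2\kappa}(|\xi|+|\xi'|)^{2\alpha-2\kappa}\le C\langle\xi-\xi'\rangle^{2\alpha}\langle\xi\rangle^{\alpha-\kappa}\langle\xi'\rangle^{\alpha-\kappa}.
\]
Since $\widehat\eta$ decays rapidly, Plancherel's theorem and Young's inequality give, for $f,g\in C_c^\infty(\Rd)$,
\begin{equation}\label{eq:comm}
\Big|\int f\big(\eta Lg-L(\eta g)\big)\Big|\le C_\eta\|f\|_{H^{\alpha-\kappa}}\|g\|_{H^{\alpha-\kappa}}.
\end{equation}

\emph{Step 3: nested cutoffs.} Put $p:=2d+2\lceil\alpha\rceil$ and fix an integer $N\ge2p(d+2\alpha)/(\kappa\gamma)$. Fix $\eta_0,\dots,\eta_N\in C_c^\infty(B_{3/8})$ with values in $[0,1]$, such that $\eta_0=1$ on $B_{5/16}$ and $\eta_{l+1}=1$ near $\supp\eta_l$. These choices depend only on $d,s,\beta$. Let
\[
v_l:=\eta_lv,\qquad E_l:=\int v_lLv_l\ge0.
\]
By (F2), $|L(v-v_{l+1})|\le C\eps_1$ on $\supp\eta_l$. We take $\eps_1$ so small that this bound is at most $1/(2\Lambda)$. Then \eqref{eq:compl} gives
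\[
\int v_l\,\eta_lLv_{l+1}+\frac1{2\Lambda}\int\eta_l^2v\le Cr^\gamma.
\]
Since $v_l=\eta_lv_{l+1}$, it follows from \eqref{eq:comm} that
\[
E_l+\int\eta_l^2v\le Cr^\gamma+C\|v_{l+1}\|_{H^{\alpha-\kappa}}^2.
\]
We split the last norm at the frequency $P:=\theta^{-1/(2d+4\alpha)}\ge1$. As $|\widehat v_{l+1}|\le\|v_{l+1}\|_{L^1}\le\theta$,
\[
\|v_{l+1}\|_{H^{\alpha-\kappa}}^2\le CP^{d+2\alpha}\theta^2+CP^{-2\kappa}E_{l+1}=C\theta^{3/2}+CP^{-2\kappa}E_{l+1}.
\]
Using the last two inequalities for $l=0,\dots,N-1$, we obtain
\[
\int\eta_0^2v\le C\big(r^\gamma+\theta^{3/2}\big)+CP^{-2\kappa N}E_N.
\]
The derivatives of $v_N$ of order at most $\lceil\alpha\rceil$ are bounded by $Cr^{-d-\lceil\alpha\rceil}\theta$. Thus $E_N\le Cr^{-p}\theta^2\le C\theta^{2-2p/\gamma}$, and our choice of $N$ gives $P^{-2\kappa N}E_N\le C\theta^2$. Finally, $r^\gamma\le h^\gamma+\theta^2$ and $\int_{B_{1/4}}w\le\int\eta_0^2v$. This proves the lemma.
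\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:decay}]
Let $R_l:=4^{-l}$ and
\[
\Theta_l:=\max\{\theta_i(R_l):y_i\in B_{1+R_l}\},\qquad S_l:=\eps+\Theta_0+\dots+\Theta_l.
\]
Then $\Theta_0\le\eps$. Decomposing $\Rd$ into annuli about $y_i$ shows that
\begin{equation}\label{eq:tail}
T_i(R_l)\le C_1S_l\qquad\text{for }y_i\in B_{1+R_l},
\end{equation}
with $C_1=C_1(d,s)\ge1$. Decrease $\eps_1$ so that the constant $C$ of Lemma~\ref{lem:step} satisfies $C\eps_1^{1/2}\le1/2$, and assume $\eps_0\le1/8$.

Suppose that $C_1S_l\le\eps_1$ and $R_l\ge h/\eps$. If $m\le l$ and $y_i\in B_{1+R_{m+1}}$, then $B(y_i,R_m/2)\subset B_{1+R_m}$. By \eqref{eq:tail}, Lemma~\ref{lem:step} applies at scale $R_m$, and
\[
\Theta_{m+1}\le\tfrac12\Theta_m+C(h/R_m)^\gamma\qquad(0\le m\le l).
\]
Summation gives $S_{l+1}\le C_2\eps^\gamma$, where $C_2\ge2$ is independent of $l$ and $\eps$. If $C_1C_2\eps_0^\gamma\le\eps_1$, the induction starts at $l=0$ and continues as long as $R_l\ge h/\eps$. The theorem follows from \eqref{eq:tail}, because $T_i(R)$ is decreasing in $R$.
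\end{proof}

\subsection{Proofs of Section~\ref{sec:sep}}

From now on $h:=n^{-1/d}$. For a $(Q,s)$-Fekete set put
\[
\mu_i:=\frac1{n-1}\sum_{j\ne i}\delta_{x_j}.
\]
Moving one point at a time shows that
\begin{equation}\label{eq:onepoint}
x_i\text{ minimizes }U_s^{\mu_i}+Q\text{ over }\Sd.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:field}]
Fix $\beta'$ with $\beta<\beta'<\min\{1,\alpha\}$ and $2\beta'\ne1$. As $\mu_{Q,s}$ has bounded density in $\Omega$, its potential belongs to the local H\"older class $C^{2\beta'}(\Omega)$, understood as $C^{1,2\beta'-1}$ if $2\beta'>1$. By Proposition~\ref{prop:basic}(i), \eqref{eq:hyp} and continuity, $U_s^{\mu_{Q,s}}+Q$ is constant on $\Omega$. For $x_i\in\Omega$ define, on all of $\Sd$,
\[
\nu_i:=\mu_i-\mu_{Q,s},\qquad u_i:=U_s^{\nu_i}+c_i,\qquad c_i:=-U_s^{\nu_i}(x_i).
\]
Then $u_i(x_i)=0$, and $u_i\ge0$ on $\Omega$ by \eqref{eq:onepoint}. Since $\nu_i$ has total mass zero, $c_i=\int u_i\,d\sigma_d$.

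\emph{Step 1: three properties of $u_i$.} First, $x_j\ne x_i$ for $j\ne i$. For $s\ge0$ this is because the energy is finite. If $s<0$ and $x_i$ were repeated, then near $x_i$ we would have $u_i=-c|x-x_i|^{-s}+f$ with $f\in C^{2\beta'}$ and $f(x_i)=0$. As $2\beta'>-s$, this function is negative near $x_i$ in any direction in which the linear part of $f$, if there is one, is nonpositive. That is a contradiction. Hence $u_i$ is $C^{2\beta'}$ near its minimum point $x_i$, and
\begin{equation}\label{eq:flat}
u_i(x)=O(|x-x_i|^{2\beta'})\qquad\text{as }x\to x_i.
\end{equation}

Second, for every compact $K'\subset\Omega$,
\begin{equation}\label{eq:small}
\max_{x_i\in K'}\|u_i\|_{L^1(\sigma_d)}\to0\qquad\text{as }n\to\infty,
\end{equation}
uniformly over Fekete sets. To see this, take any sequence of Fekete sets and indices $i=i(n)$ with $x_i\to x^*\in K'$. By Proposition~\ref{prop:basic}(iii), $\nu_i\to0$ weak-star, so $U_s^{\nu_i}\to0$ in $L^1(\sigma_d)$. Since $u_i\ge0$ on $\Omega$, we get $\liminf c_i\ge0$. Lower semi-continuity of the kernel gives $\liminf U_s^{\mu_i}(x_i)\ge U_s^{\mu_{Q,s}}(x^*)$. As $U_s^{\mu_{Q,s}}$ is continuous at $x^*$, we get $\limsup c_i\le0$. This proves \eqref{eq:small}.

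Third, let $\tau\ge0$ and $s+\tau>0$. If $x_i,x_j\in\Omega$ and $x,x'\in\Omega\setminus X_n$ have mutual distances at most $R$, then
\begin{equation}\label{eq:exch}
u_i(x)\le u_j(x)+u_i(x')+Ch^dR^\tau\sum_{z\in\{x,x'\}}\big(|z-x_i|^{-s-\tau}+|z-x_j|^{-s-\tau}\big).
\end{equation}
Indeed, $u_i-u_j$ differs by a constant from $[k_s(\cdot,x_j)-k_s(\cdot,x_i)]/(n-1)$. Subtract the values at $x$ and $x'$, and use $u_j(x')\ge0$ together with
\[
|k_s(t)-k_s(R)|\le CR^\tau t^{-s-\tau}\qquad(0<t\le R).
\]

\emph{Step 2: transfer to $\Rd$.} Let $x_0\in K$. Let $\pi:\Rd\to\Sd\setminus\{-x_0\}$ be an inverse stereographic projection composed with a dilation, chosen so that $\pi(0)=x_0$ and $\pi(\overline{B_5})\subset\Omega$. Then
\[
|\pi(y)-\pi(y')|=\frac{|y-y'|}{g(y)g(y')},
\]
where $g$ is smooth and comparable to $1+|y|$, and the Jacobian of $\pi$ is $g^{-2d}$. With $\omega:=g^s$,
\begin{equation}\label{eq:conf}
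k_s(\pi(y),\pi(y'))=\begin{cases}\omega(y)\omega(y')k_s(y,y'),&s\ne0,\\ k_0(y,y')+\log g(y)+\log g(y'),&s=0.\end{cases}
\end{equation}
As $s+d+2\alpha=2d$, we have $\|\omega^{-1}f\circ\pi\|_*\le C\|f\|_{L^1(\sigma_d)}$ for every $f$.

Let $\varphi\in C_c^\infty(\Rd)$. By (F3), \eqref{eq:conf} and $\int L\varphi=0$, the function
\[
x\mapsto\int\omega(y)^{-1}k_s(\pi(y),x)L\varphi(y)\,dy
\]
equals $c_0(\omega\varphi)\circ\pi^{-1}$, extended by zero at $-x_0$, up to an additive constant when $s=0$. We integrate against $\nu_i$, which has total mass zero, and find
\[
L(\omega^{-1}U_s^{\nu_i}\circ\pi)=c_0\,\omega\,\pi^*\nu_i,
\]
where $\pi^*\nu_i$ is the measure transported to $\Rd$.

Choose $\chi\in C_c^\infty(B_5)$ with $0\le\chi\le1$ and $\chi=1$ on $B_4$. Put $y_j:=\pi^{-1}(x_j)$ for $x_j\in\pi(B_3)$, and
\[
w_i:=\chi\,\omega^{-1}\,u_i\circ\pi\ge0\qquad(y_i\in B_2).
\]
The function $L(\omega^{-1})$ is bounded on $B_3$, and $|c_i|\le\|u_i\|_{L^1}$. Hence (F2) gives
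\begin{equation}\label{eq:pde}
Lw_i=c_0\,\omega\,\pi^*\nu_i+f_i\quad\text{in }B_3,\qquad|f_i|\le C\|u_i\|_{L^1(\sigma_d)}.
\end{equation}

We now check the hypotheses of Theorem~\ref{thm:decay}, with $\Lambda$ independent of $n$. For large $n$, condition (a) follows from \eqref{eq:pde}, \eqref{eq:hyp} and \eqref{eq:small}, with $m_j=c_0\omega(y_j)/(n-1)$ comparable to $h^d$. Condition (b) is \eqref{eq:flat}. For (c), apply \eqref{eq:exch} with $\tau=2\beta$, $x=\pi(y)$ and $x'=\pi(y')$. Then integrate over $y\in B(y_j,r)$ and average over $y'\in B(y_i,r)$, using $s+2\beta<d$.

Fix a small $\eps$. By \eqref{eq:small}, $\|w_i\|_{L^1}\le\eps$ for large $n$. Theorem~\ref{thm:decay} yields
\begin{equation}\label{eq:micro}
T_i(R)\le C\eps^\gamma\le1\qquad(y_i\in B_1,\ h/\eps\le R\le1).
\end{equation}

\emph{Step 3: separation.} Let $y_i\in B_1$ and $R=h/\eps$. Lemma~\ref{lem:min}, rescaled to $B(y_i,R)$, gives
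\[
\frac{m_j}{R^d}\Big(\frac{R}{|y_i-y_j|}\Big)^{s+2\beta}\le C\qquad\text{if }j\ne i\text{ and }|y_i-y_j|<R/4.
\]
Here $m_j/R^d\ge c\eps^d$ and $s+2\beta>0$. Since $\eps$ is fixed, $|y_i-y_j|\ge ch$ for all $j\ne i$.

\emph{Step 4: covering.} Let $z\in B_{1/2}$, let $y_i$ be a nearest point to $z$, and put $R=|z-y_i|$. For large $n$ we have $R<1/4$, uniformly in $z$, by Proposition~\ref{prop:basic}(iii) and \eqref{eq:hyp}. Suppose $R\ge h/\eps$. The function $\varphi=\psi((\cdot-z)/R)$ vanishes at every $y_j$. By (a), (F1) and \eqref{eq:micro},
\[
\Lambda^{-1}R^d\le\int\varphi\rho_i=-\int w_iL\varphi\le CR^dT_i(R)\le C\eps^\gamma R^d.
\]
This is impossible if $\eps$ was chosen small enough. So $R<h/\eps$.

Finitely many sets $\pi(B_{1/2})$ cover $K$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:critical}]
The distance from a fixed point has density $b_dr^{d-1}(1-r^2/4)^{d/2-1}$ under $\sigma_d$, for a constant $b_d>0$. Put
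\[
\delta:=\delta(X_n),\qquad Y:=\log(1/\delta),\qquad\lambda:=\max_i\,b_d^{-1}\sum_{j\ne i}|x_i-x_j|^{-d}.
\]
By \eqref{eq:onepoint} and boundedness of $Q$,
\begin{equation}\label{eq:polar}
b_d^{-1}\sum_j|x-x_j|^{-d}\ge\lambda-Cn\qquad(x\in\Sd).
\end{equation}
For small $c$, the complement of the caps $D(x_j,ch)$ has measure at least $1/2$. Averaging over it gives $\lambda\le Cn\log n$. Since $\delta\le Ch$, we conclude that $\lambda\le CnY$ for large $n$.

\emph{Step 1: decomposition into scales.} For $0<t\le1$ let $a_t(r):=Z_t^{-1}(1-r/t)_+$, where $Z_t=b_dt^d(1+O(t^2))/(d(d+1))$ is chosen so that
\[
A_tf(x):=\int a_t(|x-x'|)f(x')\,d\sigma_d(x')
\]
preserves constants. Let $K_t(r):=\int_t^1a_\tau(r)\,d\tau/\tau$. From $r^{-d}=d(d+1)\int_0^\infty(1-r/\tau)_+\tau^{-d-1}d\tau$ we get
\begin{equation}\label{eq:split}
b_d^{-1}r^{-d}=K_t(r)+J_t(r)+O\big((t+r)^{1-d}\big)\qquad(0<r\le2).
\end{equation}
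Here $J_t\ge0$ is the contribution of $\tau<t$. It vanishes for $r\ge t$ and is at least $cr^{-d}$ for $r\le t/2$. Define
\[
m_t(x):=\sum_ja_t(|x-x_j|),\qquad M_t:=\max m_t,\qquad F_t(x):=\int_t^1m_\tau(x)\frac{d\tau}{\tau}.
\]
Then $M_t\ge n$ and $M_t\ge ct^{-d}$. A cap of radius $\tau\ge t$ contains at most $CM_t\tau^d$ points. Consequently $M_\tau\le CM_t$ for $\tau\ge t$, both $m_t$ and $F_t$ have Lipschitz constant at most $CM_t/t$, and $\sum_j(t+|x-x_j|)^{1-d}\le CM_t$. Since $K_t(0)\le CM_t$, \eqref{eq:split} gives for every $i$
\begin{equation}\label{eq:upper}
F_t(x_i)+c\sum_{0<|x_i-x_j|\le t/2}|x_i-x_j|^{-d}\le\lambda+CM_t.
\end{equation}

Zonal convolutions commute, so $A_tm_\tau=A_\tau m_t$. By the Lipschitz bounds, this function equals $m_t+O(M_t\tau/t)$ for $\tau\le t$ and $m_\tau+O(M_tt/\tau)$ for $\tau\ge t$. Writing $t=\delta e^y$ with $0<y\le Y$, we obtain
\begin{equation}\label{eq:avg}
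A_tF_\delta=F_t+ym_t+O(M_t).
\end{equation}
Moreover, $\frac{d}{dy}(F_t/y)=-(F_t+ym_t)/y^2$ and $F_1=0$. Thus
\begin{equation}\label{eq:ode}
F_t=y\int_y^Y\big(F_{\delta e^z}+z\,m_{\delta e^z}\big)\frac{dz}{z^2}.
\end{equation}

\emph{Step 2: a lower bound for $F_t$.} Every $x$ lies within $\delta$ of a point $x'$ with $\dist(x',X_n)\ge\delta/4$. Indeed, if $|x-x_j|<\delta/4$, take $x'$ with $|x'-x_j|=\delta/2$; otherwise take $x'=x$. With $r_j=|x-x_j|$, \eqref{eq:split} gives
\[
b_d^{-1}|x'-x_j|^{-d}\le K_\delta(r_j)+CG(r_j),\qquad G(r):=\delta(\delta+r)^{-d-1}+(\delta+r)^{1-d}.
\]
By \eqref{eq:polar} at $x'$, we have $F_\delta(x)+C\sum_jG(|x-x_j|)\ge\lambda-Cn$. We apply $A_t$ to this inequality. The sum becomes $\int G(|x-x''|)m_t(x'')\,d\sigma_d(x'')\le CM_t$, so \eqref{eq:avg} yields
\begin{equation}\label{eq:lower}
F_t+ym_t\ge\lambda-CM_t.
\end{equation}
By \eqref{eq:ode} and $\lambda\le CnY$,
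\[
F_t\ge(\lambda-CM_t)(1-y/Y)\ge\lambda-C(M_t+ny).
\]

\emph{Step 3: separation.} Combining the last inequality with \eqref{eq:upper}, we find for every $i$
\begin{equation}\label{eq:near}
\sum_{0<|x_i-x_j|\le t/2}|x_i-x_j|^{-d}\le C(M_t+ny).
\end{equation}
Some cap of radius $t/4$ contains $q$ points, with $q$ comparable to $M_tt^d$. By the pigeonhole principle, at least $cq^2(\tau/t)^d$ pairs of distinct points among these are within distance $\tau$, whenever $Ctq^{-1/d}\le\tau\le t$. Integrate this count against $\tau^{-d-1}d\tau$. If $q$ exceeds a constant, it follows that the left side of \eqref{eq:near} is at least $cM_t\log q$ for one of the points. Hence either $q\le C$ or $M_t\le Cny$. In both cases $M_t\le C(t^{-d}+ny)$.

For $y\ge1$, we apply \eqref{eq:near} to a closest pair and get
\[
\delta^{-d}\le C\big(e^{-dy}\delta^{-d}+ny\big).
\]
Fix $y$ with $Ce^{-dy}\le1/2$; this $y$ is less than $Y$ for large $n$. Then $\delta^{-d}\le Cn$.

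\emph{Step 4: covering.} We now know that $M_t\le Cn$ for all $t\ge\delta$. Given $x$, let $x_i$ be a nearest point and put $t=\max\{\delta,\min\{1,|x-x_i|\}\}$. Since $m_\tau(x)=0$ for $\tau\le|x-x_i|$, the Lipschitz bound and \eqref{eq:upper} give
\[
F_\delta(x)=F_t(x)\le F_t(x_i)+Cn\le\lambda+Cn.
\]
Together with \eqref{eq:avg} and \eqref{eq:lower}, this shows that $F_t+ym_t=\lambda+O(n)$ for all $t=\delta e^y\le1$. By \eqref{eq:ode}, $F_t=\lambda-y\lambda/Y+O(n)$, and so $m_t=\lambda/Y+O(n/y)$. The mean of $m_t$ is $n$, hence $m_t=n(1+O(1/y))$ uniformly on $\Sd$. For a large fixed $y$ we get $m_t>0$ everywhere. Thus every cap of radius $\delta e^y\le Ch$ meets $X_n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
For $-2<s<d$ we have $\mu_{0,s}=\sigma_d$, and Theorem~\ref{thm:field} applies with $K=\Omega=\Sd$. For $s=d$ use Theorem~\ref{thm:critical}. For $s>d$ the two bounds are the known results of \cite{KS} and \cite{HSW}.

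Finitely many $n$ remain. For each of them the minimizers form a compact set, and each minimizer consists of distinct points (for $s<0$, by Step~1 of the proof of Theorem~\ref{thm:field}). So the constants can be adjusted to include these $n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:disc}]
We keep the notation of the proof of Theorem~\ref{thm:field}, with finitely many charts covering $\Sd$. Let
\[
p:=\min\{d-s,3/2\},\qquad\tau:=2\alpha-p.
\]
Then $\tau\ge0$ and $s+\tau=d-p\in(0,d)$. For a suitable constant $A$, the caps $D(x_j,Ah)$ cover $\Sd$ with bounded overlap. By \eqref{eq:micro}, the mean of $u_j$ over $D(x_j,Ah)$ is at most $Ch^{2\alpha}$.

Let $t\ge h$ and $|x_i-x_j|\le Ct$. Averaging \eqref{eq:exch} over $x\in D(x_j,Ah)$ and $x'\in D(x_i,Ah)$ shows that the mean of $u_i$ over $D(x_j,Ah)$ is at most $Ch^{2\alpha}(t/h)^\tau$. Summing over $j$, we get
\[
\int_{D(x_i,t)}u_i\,d\sigma_d\le Ct^{d+2\alpha}(h/t)^p\qquad(h\le t\le2).
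\]
Consequently $\|u_i\|_{L^1}\le Ch^p$ and $T_i(t)\le C(h/t)^p$ for $h\le t\le1$.

Let $t_0$ be a small constant and $h\le t\le t_0$. Call $\varphi$ a \emph{bump of size $t$} if it is supported in a cap of radius $t$ and its derivatives of order $m$ are bounded by $C_mt^{-m}$. Choose $x_i$ within $Ah$ of the center of the cap, and test \eqref{eq:pde} with $\omega^{-1}\varphi\circ\pi$. By (F1),
\[
\Big|\int\varphi\,d\nu_i\Big|\le Ct^d\big(T_i(t)+\|u_i\|_{L^1}\big)\le Ct^d(h/t)^p.
\]
Since $p\le d$, it follows that
\begin{equation}\label{eq:bump}
\Big|\sum_j\varphi(x_j)-n\int\varphi\,d\mu_{Q,s}\Big|\le C(t/h)^{d-p}.
\end{equation}

A Whitney partition of unity writes $\mathbf{1}_D$ as a sum of bumps plus a remainder with values in $[0,1]$ that is supported within $Ch$ of $\partial D$. The bumps have dyadic sizes $t\in[h,Mh]$, and there are $O((Mh/t)^{d-1})$ of each size. By separation and \eqref{eq:hyp}, the remainder contributes $O(M^{d-1})$. By \eqref{eq:bump}, the bumps contribute at most
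\[
CM^{d-1}\sum_{1\le2^l\le M}2^{l(1-p)}.
\]
The three cases of the theorem are $p>1$, $p=1$ and $p=d-s<1$.
\end{proof}

\subsection{Proofs of Section~\ref{sec:ex}}

\begin{proof}[Proof of Proposition~\ref{prop:counter}]
We first find a compactly supported positive measure $\mu^*$ on $\Rd$ that has no bounded density, and a function $P^*$, smooth near $\supp\mu^*$, such that $P^*\le U_s^{\mu^*}$ there, with equality on $\supp\mu^*$.

If $s<d-3$, let $\mu^*$ be surface measure on $\partial B_1$. Since $s+2<d-1$, its potential is a radial $C^2$ function $f(|y|)$. We take $P^*=f(1)+f'(1)(|y|-1)-C(|y|-1)^2$ with $C$ large.

If $d-3\le s<d-2$, let $d\mu^*=(1-|y|^2)^{(s+2-d)/2}dy$ on $B_1$. This is a multiple of the $(s+2)$-equilibrium measure of the ball. Hence $U_{s+2}^{\mu^*}$ is constant on the ball and no larger elsewhere \cite[Chapter~II]{La}. We have $\Delta U_s^{\mu^*}=-cU_{s+2}^{\mu^*}$ with $c>0$. So, for a suitable $b$, the continuous radial function $U_s^{\mu^*}+b|y|^2$ is subharmonic in $\Rd$ and harmonic in $B_1$. It therefore equals a constant $a$ on $\overline{B_1}$ and is at least $a$ elsewhere. We take $P^*=a-b|y|^2$.

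Let $\pi$ be an inverse stereographic projection, and let $\mu$ be the image of $\omega^{-1}\mu^*$ under $\pi$, normalized to have mass one. By \eqref{eq:conf}, there is a function $P$, smooth near $\supp\mu$, with $P\le U_s^\mu$ there and equality on $\supp\mu$. Take a smooth cutoff $\chi$ with values in $[0,1]$, supported in that neighborhood and equal to one on $\supp\mu$. Set
\[
Q:=-\chi P-(1-\chi)\min_{\Sd}U_s^\mu.
\]
Then $Q$ is smooth and $U_s^\mu+Q\ge0$, with equality on $\supp\mu$. By Proposition~\ref{prop:basic}(ii), $\mu_{Q,s}=\mu$. If $\delta(X_n)\ge cn^{-1/d}$ along a subsequence, then Proposition~\ref{prop:basic}(iii) gives $\mu\le C\sigma_d$, which is false.

Finally, let $s>0$. The map $f\mapsto U_s^{f\sigma_d}$ acts on spherical harmonics of degree $\ell$ by a positive factor comparable to $(1+\ell)^{s-d}$; see \cite[Section~2]{MM}. So $Q=U_s^{f\sigma_d}$ for a smooth $f$. Adding a large constant to $Q$ makes $f$ positive and does not change the Fekete sets.
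\end{proof}

\end{document}
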